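# Controlling the Navier–Stokes equations with finitely many localised forces by guiding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agrachev asked whether the Navier–Stokes equations on a torus can be controlled, approximately and in finite-dimensional projections, by a force ranging over a finite-dimensional space of fields that are supported in a prescribed open set and do not depend on the viscosity. We show that the answer is yes for every open set, using nine explicit smooth divergence-free fields in dimension two and fourteen in dimension three. The same fields bring any initial state exactly to rest in any positive time. The force that achieves this can be viewed as a guiding force: it can be computed from a conditioned linear auxiliary process, and a Lyapunov function justifies the passage to the terminal time. The method also shows that the low-mode forces of Agrachev and Sarychev can bring the fluid exactly to rest.

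## 1. Introduction

### 1.1. Problem description and motivation

A fluid is usually driven by a few devices of fixed shape, placed in a small part of the domain. To model this, consider
$$\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla P=\eta,\qquad \operatorname{div}u=0,\tag{1.1}$$
on $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, where $d\in\{2,3\}$, $\nu>0$, and the force $\eta(t)$ must lie in a given space $E$. One would like $E$ to be finite-dimensional and to consist of fields supported in a small open set $\omega$.

Each restriction on its own is well understood. If all forces supported in $\omega$ are allowed, the fluid can be steered exactly to rest (Coron & Fursikov, 1996; Fursikov & Imanuvilov, 1999). If $E$ is spanned by a few suitable Fourier modes, the equation is approximately controllable and controllable in finite-dimensional projections. This is due to Agrachev & Sarychev (2005, 2006) for $d=2$ and to Shirikyan (2006, 2007) for $d=3$; see also Nersesyan (2015).

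Agrachev (2014) posed the problem of obtaining the last two properties under both restrictions at once, with $E$ independent of $\nu$. The closest results known to us are the following. Nersesyan & Rissel (2025) prove approximate controllability for $d=2$ and special sets $\omega$. Their force is determined by finitely many scalar functions, but its spatial profiles change with time, so it does not lie in a fixed finite-dimensional space. Rissel (2025) solves a version of the problem for the planar Boussinesq system. Local exponential stabilisation is possible with finitely many localised profiles, whose number depends on the viscosity and the target (Barbu et al., 2011). For mixing under localised noise, see Liu et al. (2026).

A second question is whether a finite-dimensional force, localised or not, can bring every initial state exactly to rest. To our knowledge this has also remained open, even for small data. Shirikyan (2008) showed that for the Euler equations such a force cannot reach all states exactly.

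### 1.2. Approach: controlling by guiding

Our construction resembles, and borrows its terminology from, the guided processes of Corstanje, van der Meulen & Schauer (2021), which extend those of Schauer et al. (2017). To make a nonlinear diffusion satisfy $LX_T=v$, they add the drift $a\nabla\log\tilde h$, where $\tilde h$ is the Gaussian $h$-function of a linear auxiliary process. The difficulty lies in the limit $t\uparrow T$, where this drift is singular. They resolve it with a Lyapunov function that absorbs the difference between the true and the auxiliary dynamics.

In our setting, the analogue of $L$ is the projection onto frequencies at most $N$. The auxiliary process is the linearisation of (1.1), with noise in $E$, around a weak stirring motion that starts and ends at rest. The stirring moves the fluid slightly past the forcing profiles, so that finitely many of them can act on all these frequencies at a cost below $e^{N^{5/4}}$. Viscosity more than repays this cost. We let $N\to\infty$ along stages that accumulate at a finite time.

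Several ingredients have a history in control theory. The mean of the Gaussian guiding drift is the classical minimum-energy control. Linearising around a loop is the return method of Coron (1996), used with low modes by Nersesyan (2021). Alternating control and dissipation goes back to Lebeau & Robbiano (1995); see Xiang (2023) for the Navier–Stokes equations. Moving actuators appear in Castro & Zuazua (2004), and uniform convection through $\omega$ in Nersesyan & Rissel (2025). Large states are handled by a saturation argument in the style of Agrachev and Sarychev, in a form close to Glatt-Holtz et al. (2018).

### 1.3. Contribution

Theorem 3.3 gives conditions on $E$ under which, in any positive time, every state can be steered exactly to rest, and also arbitrarily close to any target while matching a finite-dimensional projection exactly. Our main result, Theorem 4.2, verifies these conditions for an explicit space supported in an arbitrary open set and independent of $\nu$. This solves Agrachev's problem and answers the second question as well. Theorem 5.1 verifies them for low Fourier modes, under a sharp condition on the modes. We do not treat domains with boundary, or exact steering to arbitrary nonzero trajectories.

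### 1.4. Outline

Section 2 introduces the auxiliary process and the guided solution. Section 3 contains the general theorem and two tools for checking its hypotheses. Sections 4 and 5 treat localised forces and Fourier modes. Technical proofs are placed in the appendices.

### 1.5. Frequently used notation

$H^s$ is the space of real, divergence-free, mean-zero fields with $\|u\|_s^2=\sum_k|k|^{2s}|\hat u_k|^2<\infty$. A divergence-free force supported in a small ball cannot change the mean velocity, which is why we fix the mean.

The state space is $H=H^2$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. The $L^2$ pairing is $(\cdot,\cdot)$. We write $\Pi_F$ for the orthogonal projection of $H$ onto $F$, and $\pi_N$ for the projection onto the space $H_N$ of fields with frequencies $|k|_\infty\le N$.

Points of the torus are denoted by $z$, and $D_r$ is the open ball of radius $r$ around $0$. We put $f^\sigma=f(\cdot-\sigma)$. The Leray projection is $\mathcal Pf=f-\nabla\Delta^{-1}\operatorname{div}f$. Constants $c,C>0$ may depend on $\nu$ and $E$, but never on $N$.

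## 2. General setting, auxiliary process and guided solutions

With $A=\nu\Delta$ and $B(u,v)=-\frac12\mathcal P\operatorname{div}(u\otimes v+v\otimes u)$, equation (1.1) reads
$$\dot u=Au+B(u,u)+\eta.\tag{2.1}$$
We use the standard estimates
$$\|B(u,v)\|_{s-1}\le C\|u\|_s\|v\|_s\quad(s=2,3),\qquad |\langle B(w,v),v\rangle|\le C\|w\|_{C^3}\|v\|^2.\tag{2.2}$$
Solutions are understood in $C([0,T];H)\cap L^2(0,T;H^3)$. For smooth $\eta$ and $x\in H$ there is a unique local solution $S_t(x,\eta)$, and it continues as long as its $H$-norm stays bounded (Constantin & Foias, 1988). Every assertion about $S_t(x,\eta)$ below includes its existence.

Let $E\subset H$ be a finite-dimensional space of smooth fields. A *control of duration $T$* is an element of $C_c^\infty((0,T);E)$, extended by zero. For a control $f$ we put $|f|_m=\max_{i\le m}\sup_t\|\partial_t^if(t)\|$.

**Definition 2.1** (Stirring). A control $\bar u$ is a *stirring* if $\bar\eta=\dot{\bar u}-A\bar u-B(\bar u,\bar u)$ takes values in $E$.

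Given a stirring of duration $\ell\le1$, let $\tilde B(t)=A+2B(\bar u(t),\cdot)$ and let $J_{s,t}$ be the propagator of $\dot y=\tilde B(t)y$. If $|\bar u|_0\le1$, the energy inequality and (2.2) show that solutions of $\dot y=\tilde By+f$ on $[s,t]\subset[0,1]$ satisfy
$$\sup_{[s,t]}\|y\|+\|y\|_{L^2(s,t;H^3)}\le C\Big(\|y(s)\|+\int_s^t\|f\|\Big).\tag{2.3}$$
For a smooth field $e$ we also have
$$\partial_sJ_{s,t}e=-J_{s,t}\tilde B(s)e.\tag{2.4}$$

Fix $\chi\in C_c^\infty(0,1)$ with $\chi=1$ on $[\frac14,\frac34]$. The *auxiliary process* is
$$d\tilde X_t=\tilde B(t)\tilde X_t\,dt+\chi(t/\ell)\,dW_t,$$
where $W$ is a standard Brownian motion in $E$. Set
$$L(t)=\pi_NJ_{t,\ell},\qquad \tilde a(t)=\chi(t/\ell)^2\,\Pi_E,\qquad M=\Big(\int_0^\ell L(t)\tilde a(t)L(t)^*\,dt\Big)^{-1},$$
provided the inverse exists on $H_N$. If $\tilde X_0=x$, then $\pi_N\tilde X_\ell$ is Gaussian with mean $L(0)x$ and covariance $M^{-1}$. Conditioning it to vanish adds a drift $\tilde a\nabla\log\tilde h$, whose mean under the conditioned law is
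$$\eta_x(t)=-\tilde a(t)L(t)^*ML(0)x.\tag{2.5}$$
Only this formula is used in the proofs.

**Definition 2.2** (Guided solution). We call $\eta_x$ the *guiding force* and $u^\circ(t)=S_t(x,\bar\eta+\eta_x)$ the *guided solution* from $x$.

**Proposition 2.3.** Suppose that $|\bar u|_0\le1$, that $M$ exists, and that $|\eta_x|_0\le\Lambda\|x\|$ for all $x$, where $\Lambda\ge1$. Let $\ell\le\tau\le1$. If $\Lambda\|x\|\le c$, then $\sup_{t\le\tau}\|u^\circ(t)-\bar u(t)\|\le C\Lambda\|x\|$, and
$$\|u^\circ(\tau)\|+\|S_\tau(0,\bar\eta-\eta_x)-J_{0,\tau}x\|\le C\Lambda e^{-\nu N^2(\tau-\ell)}\|x\|+C\Lambda^2\|x\|^2.\tag{2.6}$$

*Proof.* Let $\dot y=\tilde By+\eta_x$ with $y(0)=x$. By (2.5),
$$\pi_Ny(\ell)=L(0)x+\int_0^\ell L(t)\eta_x(t)\,dt=0.$$
The left side of (2.3) is at most $C\Lambda\|x\|$. After time $\ell$ we have $\dot y=Ay$, so $\|y(\tau)\|\le C\Lambda e^{-\nu N^2(\tau-\ell)}\|x\|$.

The path $\bar u+y$ solves (2.1) with force $\bar\eta+\eta_x-B(y,y)$, and $\int_0^\tau\|B(y,y)\|\le C\Lambda^2\|x\|^2$ by (2.2). Lemma B.1 gives $\|u^\circ-\bar u-y\|\le C\Lambda^2\|x\|^2$ on $[0,\tau]$, which proves both bounds on $u^\circ$. For the second term of (2.6), repeat the argument with $J_{0,t}x-y(t)$ in place of $y(t)$. ∎

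For large states we need one more notion.

**Definition 2.4** (Realisable map). A continuous map $\Phi:H\to H$ is *realisable* if, for every compact $K\subset H$ and $\varepsilon>0$, some control $\eta$ of duration $t<\varepsilon$ satisfies $\sup_{x\in K}\|S_t(x,\eta)-\Phi(x)\|<\varepsilon$. Let $\mathcal C$ be the set of $v\in H$ such that $x\mapsto x+\lambda v$ is realisable for all $\lambda\ge0$, and let $\mathcal V=\mathcal C\cap(-\mathcal C)$.

## 3. Conditions and proof of controllability on $[0,T]$

**Assumption 3.1.** For every sufficiently large $N$ there is a stirring $\bar u_N$ of duration $\ell=N^{-2}$, and the following hold.

- **(3.1a)** For every $m$, $|\bar u_N|_m\to0$ as $N\to\infty$.
- **(3.1b)** For every unit vector $\phi\in H_N$ there are $t\in[\ell/3,2\ell/3]$ and a unit vector $e\in E$ with $|\langle\phi,J_{t,\ell}e\rangle|\ge e^{-N^{6/5}}$.
- **(3.1c)** $\mathcal V=H$.

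**Lemma 3.2.** Under (3.1a) and (3.1b), $M$ exists for large $N$, and $|\eta_x|_m\le C_me^{N^{5/4}}\|x\|$ for all $m$ and $x$.

*Proof.* By (2.3), (2.4) and (3.1a), each derivative of $t\mapsto J_{t,\ell}e$ is bounded uniformly in $N$ and in unit vectors $e\in E$. The quantity in (3.1b) therefore exceeds $\frac12e^{-N^{6/5}}$ on an interval of length $ce^{-N^{6/5}}$, on which $\chi(t/\ell)=1$. Hence
$$\int_0^\ell\langle\phi,L\tilde aL^*\phi\rangle\,dt\ge\int_0^\ell\chi(t/\ell)^2\langle\phi,J_{t,\ell}e\rangle^2\,dt\ge ce^{-3N^{6/5}},$$
so $\|M\|\le Ce^{3N^{6/5}}$. For $e\in E$ we have $\langle\eta_x(t),e\rangle=-\chi(t/\ell)^2\langle ML(0)x,J_{t,\ell}e\rangle$. Differentiation gives $|\eta_x|_m\le C_mN^{2m}e^{3N^{6/5}}\|x\|$. ∎

**Theorem 3.3.** Suppose Assumption 3.1 holds. Let $T>0$ and $u_0\in H$.

(i) There is a control $\eta$ of duration $T$ with $S_T(u_0,\eta)=0$.

(ii) For every $u_1\in H$, $\varepsilon>0$ and finite-dimensional $F\subset H$, there is a control $\eta$ of duration $T$ with
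$$\|S_T(u_0,\eta)-u_1\|<\varepsilon,\qquad \Pi_FS_T(u_0,\eta)=\Pi_Fu_1.$$

*Proof.* We first guide small states to rest, then remove the smallness condition, and finally prove (ii).

*Step 1.* Stage $j$ is the guided solution with $N=j^3$, run for time $\tau_j=2j^{-3/2}$. Then $N^2(\tau_j-\ell)\ge j^{9/2}$, and by Lemma 3.2 we may take $\Lambda=Ce^{j^{15/4}}$. Consider the Lyapunov function
$$V(j,x)=e^{j^4}\|x\|.$$
If $j$ is large and $V(j,x)\le1$, Proposition 2.3 applies and gives
$$\|u^\circ(\tau_j)\|\le C\big(e^{j^{15/4}-\nu j^{9/2}}+e^{2j^{15/4}-j^4}\big)\|x\|\le e^{-j^4/2}\|x\|.$$
Since $(j+1)^4-j^4\le j^4/2$ for $j\ge10$, it follows that $V(j+1,u^\circ(\tau_j))\le V(j,x)$.

Choose $j_0$ so large that this holds for all $j\ge j_0$ and that $T^*=\sum_{j\ge j_0}\tau_j<T/2$. Start from a state with $V(j_0,x)\le1$ and run the stages $j_0,j_0+1,\dots$ in succession. Then $V\le1$ at the start of every stage. During stage $j$, the solution $u$ and the force $\eta$ satisfy
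$$\|u\|\le|\bar u_N|_0+Ce^{j^{15/4}-j^4},\qquad |\eta|_m\le|\bar\eta_N|_m+C_me^{j^{15/4}-j^4}.$$
Both bounds tend to zero by (3.1a). Thus $\eta$, extended by zero after $T^*$, is smooth, and $u(t)\to0$ as $t\uparrow T^*$. The solution continues through $T^*$ and stays at rest.

*Step 2.* By (3.1c), a control of duration less than $T/2$ takes $u_0$ into the ball $\{V(j_0,\cdot)\le1\}$. Together with Step 1 this proves (i).

*Step 3.* By (2.3) and (2.4), the propagators $J_{0,\tau_j}$ are uniformly bounded and converge to the identity on smooth fields. Hence they converge to it uniformly on the unit ball of $F$. By (2.6) we can choose $j$ large, with $\tau_j<T/4$, and then $r<\varepsilon/2$ small, so that
$$\Phi(x)=S_{\tau_j}(0,\bar\eta-\eta_x)\quad\text{satisfies}\quad\|\Phi(x)-x\|\le r/2$$
on $K=\{x\in F:\|x\|\le r\}$. The map $\Phi$ is continuous by Lemma B.1.

By (3.1c), a single control of duration less than $T/4$ realises the translation by $u_1$ on $\Phi(K)$ with error at most $r/2$. The two controls in succession define a continuous map $\Psi$ on $K$ with $\|\Psi(x)-x-u_1\|\le r$. By Brouwer's theorem, $x\mapsto\Pi_F(x+u_1-\Psi(x))$ has a fixed point in $K$. At this point $\Pi_F\Psi(x)=\Pi_Fu_1$ and $\|\Psi(x)-u_1\|\le2r<\varepsilon$.

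We have reached the desired state from rest in some time $T'<T/2$. Precede this by the control from (i) of duration $T-T'$. ∎

### 3.1. Discussion of Assumption 3.1

Condition (3.1b) requires one stirring that detects all directions. The next proposition lets us build it one direction at a time, always treating the direction that is worst so far. The determinant argument is familiar from sequential experimental design (Wynn, 1970).

**Proposition 3.4.** Assume (3.1a). Suppose that for all large $N$ and $1\le i\le N^5$ we have vectors $g_i\in H_N$, times $t_i\in[\ell/3,2\ell/3]$ and fields $f_i$ from a fixed finite subset of $E$ such that
$$|\langle\phi_i,g_i\rangle|\ge e^{-N^{7/6}},\qquad \|L(t_i)f_i-g_i\|\le e^{-N^{3/2}}.\tag{3.2}$$
Here $\phi_i\in H_N$ is a unit eigenvector for the smallest eigenvalue of $G_{i-1}=\sum_{j<i}g_j\otimes g_j$. Then (3.1b) holds for large $N$.

*Proof.* Put $n=N^5$ and $\kappa=e^{-N^{7/6}}$. Suppose that $G_n$ has an eigenvalue below $\kappa^2$. Then so does every $G_{i-1}$, and
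$$\frac{\det(\kappa^2+G_i)}{\det(\kappa^2+G_{i-1})}=1+\langle g_i,(\kappa^2+G_{i-1})^{-1}g_i\rangle\ge1+\frac{\langle\phi_i,g_i\rangle^2}{2\kappa^2}\ge\frac32.$$
We have $\|g_i\|\le C$ by (2.3), and $\dim H_N\le CN^3$. Therefore
$$(3/2)^{N^5}\le\det(1+\kappa^{-2}G_n)\le(1+Cn\kappa^{-2})^{CN^3}\le e^{CN^{25/6}},$$
which is false for large $N$. So $G_n\ge\kappa^2$, and each unit vector $\phi\in H_N$ satisfies $|\langle\phi,g_i\rangle|\ge\kappa n^{-1/2}$ for some $i$. The second bound in (3.2) now gives (3.1b), because $7/6<6/5<3/2$. ∎

For (3.1c) we use the following rules, proved in Appendix A. For a smooth field $U$, let $X_U=2B(U,\cdot)$. This is the linearised Euler operator, and it generates a strongly continuous group $e^{sX_U}$ on each $H^m$, $m\ge0$.

**Proposition 3.5.** $\mathcal C$ is a closed convex cone, so $\mathcal V$ is a closed subspace. Moreover:

(a) $E\subset\mathcal V$.

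(b) If $\xi\in\mathcal V$ is smooth, then $B(\xi,\xi)\in\mathcal C$.

(c) If $q,\xi\in\mathcal V$ are smooth and $B(q,q)\in\mathcal V$, then $B(q,\xi)\in\mathcal V$.

(d) If $U$ is smooth and $U,\Delta U,B(U,U)\in\mathcal V$, then $e^{sX_U}\mathcal V\subset\mathcal V$ for all $s\in\mathbb R$.

## 4. Application 1: Forces supported in a small set

### 4.1. Setting and main result

Let $\omega\subset\mathbb T^d$ be open and nonempty. After a translation, $D_R\subset\omega$ for some $R<\pi$. We identify functions supported in $D_R$ with functions on $\mathbb R^d$.

We first construct flows that are uniform near the origin and have compactly supported pressure. The role of isotropy in the decay of the pressure was observed by Dobrokhotov & Shafarevich (1994). For radial $\mu\in C_c^\infty(D_R)$ and $b\in\mathbb R^d$, the field
$$Y[\mu,b]=(\Delta\mu)\,b-\nabla(b\cdot\nabla\mu)$$
is divergence-free. Choose radial $\mu_1,\dots,\mu_d\in C_c^\infty(D_R)$ with disjoint supports and equal values of $\|\Delta\mu_i\|_{L^2}$, such that $\mu_1=|z|^2/(2d-2)$ on $D_{R/2}$. With $\mathbf e_j$ the standard basis, indexed modulo $d$, define on $\mathbb R^d$
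$$U_j=\sum_{i=1}^dY[\mu_i,\mathbf e_{j+i-1}],\qquad q(z)=U_1(8z).$$
Then $U_j=\mathbf e_j$ on $D_{R/2}$. The field $q$ is supported in $D_{R/8}$ and equals $\mathbf e_1$ on $D:=D_{R/16}$.

**Lemma 4.1.** The fields $B(U_j,U_j)$ and $B(q,q)$ are supported in $D_R$.

*Proof.* We claim that $f=\operatorname{div}\operatorname{div}(U_j\otimes U_j)$ is orthogonal to all harmonic polynomials. As the supports are disjoint, $f$ is a sum of terms $\operatorname{div}\operatorname{div}(Y[\mu,b]\otimes Y[\mu,b])$. Such a term is quadratic in $b$ and invariant under simultaneous orthogonal transformations of $z$ and $b$. It therefore has the form $f_0(|z|)|b|^2+f_1(|z|)(b\cdot z)^2$, and is orthogonal to homogeneous harmonic polynomials of degree at least three.

If $h$ is harmonic of degree at most two, then $\int fh=\nabla^2h:\int U_j\otimes U_j$. By Plancherel's theorem,
$$\int U_j\otimes U_j=\|\Delta\mu_1\|_{L^2}^2\sum_i\int_{S^{d-1}}(\mathbf e_i-\zeta_i\zeta)\otimes(\mathbf e_i-\zeta_i\zeta)\,d\zeta=\|\Delta\mu_1\|_{L^2}^2\Big(1-\frac1d\Big)I,$$
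where $d\zeta$ is normalised surface measure. Hence $\int fh=0$, proving the claim.

Expanding the Newtonian kernel in harmonic polynomials shows that the Newtonian potential $P$ of $f$, with $\Delta P=f$, is supported in $D_R$. So on the torus $B(U_j,U_j)=\nabla P-\operatorname{div}(U_j\otimes U_j)$, which is supported in $D_R$. The same argument applies to $q$ after scaling. ∎

Next let $\rho_1\in C_c^\infty(D_{R/32})$ be even and nonnegative with integral one. Put $\rho_0=\rho_1*\rho_1$ and
$$\rho(z)=\sum_{n\ge1}e^{-n}n^d\rho_0(nz),\qquad p_{\alpha\beta}=(\partial_\alpha\rho)\,\mathbf e_\beta-(\partial_\beta\rho)\,\mathbf e_\alpha\quad(1\le\alpha<\beta\le d).$$
These are smooth and compactly supported in $D$. The Fourier transform of $\rho_0$ is nonnegative, and is at least $\frac12$ on the unit ball. Keeping only the term $n=\lfloor|k|\rfloor+1$ gives
$$\hat\rho_k\ge ce^{-|k|},\qquad k\in\mathbb Z^d.\tag{4.1}$$

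**Theorem 4.2.** Let $E$ be the span of
$$U_j,\ \Delta U_j,\ B(U_j,U_j)\quad(1\le j\le d),\qquad q,\ B(q,q),\qquad p_{\alpha\beta}\quad(\alpha<\beta).$$
This space consists of smooth divergence-free fields supported in $\omega$ and does not depend on $\nu$. Its dimension is at most $9$ if $d=2$ and at most $14$ if $d=3$. For every $\nu>0$, $T>0$ and $u_0\in H$, conclusions (i) and (ii) of Theorem 3.3 hold.

*Proof.* The statement on supports follows from Lemma 4.1. Conditions (3.1a) and (3.1b) are verified in Lemma 4.4, and (3.1c) in Lemma 4.6. Now apply Theorem 3.3. ∎

**Remark 4.3.** The theorem extends to $u_0\in H^1$, and to $u_0\in H^0$ if $d=2$, because the unforced solution belongs to $H$ at small positive times. By the choice of $F$, part (ii) matches any finite family of continuous linear functionals, in particular any finite-dimensional $L^2$ projection.

### 4.2. Construction of the stirring

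**Lemma 4.4.** Conditions (3.1a) and (3.1b) hold.

*Proof.* Let $\delta=e^{-N^{1/8}}$, $h=N^{-8}$ and $t_i=\ell/3+ih$ for $0\le i\le N^5+1$. For large $N$ these times lie in $[\ell/3,2\ell/3]$.

*Step 1: choice of positions.* For a unit vector $\phi\in H_N$ and $0\le s\le\ell$, the function
$$Q_{\alpha\beta}(\sigma)=\langle\phi,e^{sA}p_{\alpha\beta}^\sigma\rangle$$
is a trigonometric polynomial of degree at most $N$ in each variable. Its $k$-th coefficient has modulus
$$|k|^4e^{-\nu s|k|^2}\hat\rho_k\,|k_\alpha\hat\phi_{k,\beta}-k_\beta\hat\phi_{k,\alpha}|.$$
Since $k\cdot\hat\phi_k=0$,
$$\sum_{\alpha<\beta}|k_\alpha\hat\phi_{k,\beta}-k_\beta\hat\phi_{k,\alpha}|^2=|k|^2|\hat\phi_k|^2.\tag{4.2}$$
By (4.1) and Parseval's identity, $\sup|Q_{\alpha\beta}|\ge e^{-CN}$ for some $\alpha<\beta$. Lemma B.2 gives $\sigma\in[0,\delta]^d$ with $|Q_{\alpha\beta}(\sigma)|\ge e^{-CN^{9/8}}\ge e^{-N^{7/6}}$.

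We can therefore choose successively $\sigma_i\in[0,\delta]^d$ and $f_i\in\{p_{\alpha\beta}\}$, for $1\le i\le N^5$, so that the vectors
$$g_i=\pi_Ne^{(\ell-t_i)A}f_i^{\sigma_i}$$
satisfy the first bound in (3.2).

*Step 2: the stirring.* Let $\gamma:[0,\ell]\to[0,\delta]^d$ vanish outside $[t_0,t_{N^5+1}]$ and satisfy $\gamma(t_i)=\sigma_i$ for $1\le i\le N^5$. Between consecutive times, change the coordinates one after another, each by a rescaled copy of a fixed smooth step of duration $h/d$. Put
$$\bar u_N=-\sum_j\dot\gamma_jU_j.$$
At most one $\dot\gamma_j$ is nonzero at any time, so $B(\bar u_N,\bar u_N)=\sum_j\dot\gamma_j^2B(U_j,U_j)\in E$. Hence $\bar u_N$ is a stirring. Also $|\bar u_N|_m\le C_m\delta h^{-m-1}\to0$, which is (3.1a).

*Step 3: comparison.* For $t_i\le t\le\ell$ let $w(t)=e^{(t-t_i)A}f_i^{\sigma_i-\gamma(t)}$. Then $w(t_i)=f_i$, $\pi_Nw(\ell)=g_i$ and $\dot w=Aw+\sum_j\dot\gamma_j\partial_jw$. The formula defining $B$ gives $2B(\mathbf e_j,w)=-\partial_jw$, so
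$$\dot w-\tilde Bw=2\sum_j\dot\gamma_jB(U_j-\mathbf e_j,w).$$
The field $U_j-\mathbf e_j$ vanishes on $D_{R/2}$, while $f_i^{\sigma_i-\gamma(t)}$ is supported in $D_{R/4}$. By the Gaussian tail of the heat kernel, the $C^3$-norm of $w(t)$ outside $D_{R/2}$ is at most $Ce^{-c/\ell}$. The right side therefore has $H$-norm at most $Ce^{-cN^2}$. By (2.3), $\|L(t_i)f_i-g_i\|\le Ce^{-cN^2}$, and Proposition 3.4 applies. ∎

### 4.3. Realising all translations

Call a divergence-free vector distribution $\phi$ of Sobolev class $H^{-2}$ an *annihilator* if $(\phi,v)=0$ for all $v\in\mathcal V$. We allow $\phi$ to have nonzero mean, so constant fields are annihilators. By the Hahn–Banach theorem, an element of $H$ belongs to $\mathcal V$ if all annihilators vanish on it.

**Lemma 4.5.** Every annihilator is constant on $D$.

*Proof.* *Step 1: translates.* Let $p$ be one of the $p_{\alpha\beta}$. If a smooth field $w$ is supported in $D_{R/2}$, then $X_{U_j}w=-\partial_jw$. Thus $e^{sX_{U_j}}$ translates $w$ by $s\mathbf e_j$, as long as the support stays in $D_{R/2}$. Applying Proposition 3.5(d) to one coordinate after another gives $p^\sigma\in\mathcal V$ for $|\sigma|\le R/4$.

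*Step 2: derivatives.* By Proposition 3.5(c), $B(q,p^\sigma)\in\mathcal V$ for $|\sigma|\le R/4$. For all other $\sigma\in\mathbb T^d$, the supports of $q$ and $p^\sigma$ are disjoint, so $B(q,p^\sigma)=0$. Hence $B(q,p^\sigma)\in\mathcal V$ for every $\sigma\in\mathbb T^d$.

By (4.1) and (4.2), the translates of the $p_{\alpha\beta}$ span a dense subspace of $H^3$. By (2.2), it follows that $B(q,\xi)\in\mathcal V$ for all $\xi\in H^3$. Since $q=\mathbf e_1$ on $D$, we obtain
$$\partial_1\xi=-2B(q,\xi)\in\mathcal V\qquad\text{for all divergence-free }\xi\in C_c^\infty(D;\mathbb R^d).\tag{4.3}$$

*Step 3: stresses.* We use localised plane waves, as in convex integration (De Lellis & Székelyhidi, 2009). Let $k,b\in\mathbb R^d$ be orthonormal with $k_1\ne0$, and let $g\in C_c^\infty(D)$ be real. Put $\psi=ge^{i\lambda k\cdot z}$ and
$$\Xi=-\frac1{\lambda^2k_1}\,\partial_1\big[(k\cdot\nabla\psi)\,b-(b\cdot\nabla\psi)\,k\big]=e^{i\lambda k\cdot z}\big(gb+\lambda^{-1}r_1+\lambda^{-2}r_2\big),$$
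where $r_1,r_2$ are smooth and independent of $\lambda$. The field in square brackets is divergence-free, so $\operatorname{Re}\Xi$ and $\operatorname{Im}\Xi$ belong to $\mathcal V$ by (4.3). As $\lambda\to\infty$,
$$\operatorname{Re}\Xi\otimes\operatorname{Re}\Xi+\operatorname{Im}\Xi\otimes\operatorname{Im}\Xi=\operatorname{Re}(\Xi\otimes\bar\Xi)\to g^2\,b\otimes b\quad\text{in }C^\infty.$$
Proposition 3.5(b) gives $-\mathcal P\operatorname{div}(g^2b\otimes b)\in\mathcal C$. This holds for all unit vectors $b\ne\pm\mathbf e_1$, and by closedness for all unit vectors.

The sum of these fields over an orthonormal basis is $-\mathcal P\nabla g^2=0$. So the negative of each one is in $\mathcal C$, and each one is in $\mathcal V$. Every function in $C_c^\infty(D)$ is a difference of two squares of such functions. Consequently $\mathcal P\operatorname{div}(g\,b\otimes b)\in\mathcal V$ for all $g\in C_c^\infty(D)$ and $b\in\mathbb R^d$.

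*Step 4.* By Step 3, the symmetric gradient of an annihilator $\phi$ vanishes on $D$. Hence $\nabla\phi$ is a constant antisymmetric matrix there. This matrix is zero, because
$$0=(\phi,p_{\alpha\beta})=-(\partial_\alpha\phi_\beta-\partial_\beta\phi_\alpha)\int\rho\qquad\text{and}\qquad\int\rho>0.\qquad∎$$

It remains to spread this information over the torus. The argument is a dual form of Coron's use of potential flows.

**Lemma 4.6.** Condition (3.1c) holds.

*Proof.* Let $\mathcal N$ be the set of annihilators that vanish on $D$, and let $\Sigma$ be the closure of the union of their supports. By Lemma 4.5 it suffices to show that $\Sigma$ is empty. As $\Sigma$ is closed and disjoint from $D$, it is enough to prove that $\Sigma$ is open.

*Step 1: available flows.* Let $f\in C_c^\infty(D;\mathbb R^d)$ have mean zero, and put $U=\mathcal Pf$. By Lemma 4.5, every annihilator satisfies $(\phi,U)=(\phi,f)=0$. Thus $U\in\mathcal V$, and likewise $\Delta U=\mathcal P\Delta f\in\mathcal V$.

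The functions $\Omega_{ij}=\partial_iU_j-\partial_jU_i=\partial_if_j-\partial_jf_i$ are supported in $\operatorname{supp}f$. The field $(U\cdot\nabla)U-\frac12\nabla|U|^2$ has mean zero and components $\sum_iU_i\Omega_{ij}$. Its Leray projection is $-B(U,U)$, so $B(U,U)\in\mathcal V$ too. By Proposition 3.5(d), $e^{sX_U}$ preserves $\mathcal V$.

*Step 2: these flows preserve $\Sigma$.* Let $\Phi_s$ be the flow of $U$ on the torus. Take $|s|$ so small that $\Phi_{s'}(D)\supset\operatorname{supp}f$ for all $|s'|\le|s|$. For $\phi\in\mathcal N$, let $\phi_s$ be its push-forward as a vector field. It is divergence-free, vanishes on $\Phi_s(D)$, and solves
$$\partial_s\phi_s=-(U\cdot\nabla)\phi_s+(\phi_s\cdot\nabla)U.$$
For a smooth field $v$, the path $v_s=e^{sX_U}v$ solves $\partial_sv_s=-\mathcal P[(U\cdot\nabla)v_s+(v_s\cdot\nabla)U]$. The transport terms cancel in the derivative of the pairing, and
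$$\frac d{ds}(\phi_s,v_s)=\sum_{i,j}(\phi_{s,i},\,\Omega_{ij}v_{s,j})=0,$$
because $\phi_s$ vanishes near $\operatorname{supp}f$. By density, $(\phi_s,v)=(\phi,e^{-sX_U}v)$ for all $v\in H$.

So $\phi_s$ is an annihilator. It is constant on $D$ and vanishes on the nonempty open set $D\cap\Phi_s(D)$, hence $\phi_s\in\mathcal N$. It follows that $\Phi_s(\Sigma)\subset\Sigma$ for small $|s|$.

*Step 3: these flows move in all directions.* Fix $z_0\in\Sigma$. Let $\mathcal G$ be the Green function of $\Delta$ on the torus, which is real analytic away from $0$. Since $z_0\notin D$,
$$\mathcal Pf(z_0)=-\int\nabla^2\mathcal G(z_0-z)f(z)\,dz.$$
Suppose that $b\cdot\mathcal Pf(z_0)=0$ for all $f$ as in Step 1. Then $\nabla^2\mathcal G\,b$ is constant on $z_0-D$, and by analyticity on $\mathbb T^d\setminus\{0\}$. The singularity of $\mathcal G$ at $0$ forces $b=0$.

Hence there are $d$ such fields $U$ whose values at $z_0$ form a basis. By the inverse function theorem, the points $\Phi^1_{s_1}\circ\dots\circ\Phi^d_{s_d}(z_0)$ with small $s_i$ fill a neighbourhood of $z_0$. They lie in $\Sigma$ by Step 2. ∎

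## 5. Application 2: Finitely many Fourier modes

### 5.1. Setting and main result

Let $\mathcal Z\subset\mathbb Z^d\setminus\{0\}$ be finite with $\mathcal Z=-\mathcal Z$, and let $E$ be the space of fields with frequencies in $\mathcal Z$. It has a basis $(q_j)$ of shear flows $b\cos(l\cdot z)$ and $b\sin(l\cdot z)$ with $b\perp l$. These satisfy $B(q_j,q_j)=0$ and $\Delta q_j\in E$. Put $X_j=X_{q_j}$, and call $X_{j_n}\cdots X_{j_1}q_{j_0}$ a *word of length $n$*.

**Theorem 5.1.** Suppose that $\mathcal Z$ generates the group $\mathbb Z^d$. If $d=2$, suppose also that it contains two vectors of different lengths. Then conclusions (i) and (ii) of Theorem 3.3 hold for every $\nu>0$, $T>0$ and $u_0\in H$.

*Proof.* By Proposition 3.5(c), $\mathcal V$ contains all words. Their span is dense by Lemma 5.3, so (3.1c) holds. Lemma 5.4 gives (3.1a) and (3.1b). ∎

**Remark 5.2.** The new conclusion here is (i). The conditions on $\mathcal Z$ are those of Hairer & Mattingly (2006) and Nersesyan (2015), and backward uniqueness (Bardos & Tartar, 1973) shows that they are necessary for (i). Indeed, if $\mathcal Z$ does not generate $\mathbb Z^d$, a nontrivial translation fixes every element of $E$, and then it fixes every solution that reaches rest. If $d=2$ and all lengths agree, then $B$ vanishes on $E\times E$, and every solution that reaches rest lies in $E$.

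### 5.2. Verification of the assumptions

**Lemma 5.3.** For $N\ge2$ and $\psi\in H$ there is a word $w$ of length at most $CN$ with $|\langle\psi,w\rangle|\ge N^{-CN}\|\pi_N\psi\|$.

*Proof.* Extend $B$ complex-bilinearly. Let $P_k$ be the projection onto $k^\perp$. For $a\perp k$, $b\perp l$ and $k+l\ne0$,
$$2B(ae^{ik\cdot z},be^{il\cdot z})=-i\,P_{k+l}\big[(a\cdot l)b+(b\cdot k)a\big]e^{i(k+l)\cdot z}.\tag{5.1}$$
The left side vanishes if $k+l=0$.

*Step 1: one interaction.* Suppose that $k$ and $l$ are not parallel. Working in $\mathbb R^3$, let $\mathbf n=k\times l/|k\times l|$ and write $a=\alpha\mathbf n+\beta\,\mathbf n\times k$. For $b=\mathbf n$ and $b=\mathbf n\times l$, the projected vector in (5.1) is $|k\times l|$ times, respectively,
$$\beta\mathbf n\qquad\text{and}\qquad-\alpha\mathbf n+\beta\,\frac{|l|^2-|k|^2}{|k+l|^2}\,\mathbf n\times(k+l).$$
Call a step $k\to k+l$ *admissible* if $l\in\mathcal Z$ is not parallel to $k$ and, when $d=2$, also $|l|\ne|k|$. An admissible step turns any nonzero wave of frequency $k$ into a nonzero wave of frequency $k+l$. If $d=3$, the new amplitude can be taken parallel to $k\times l$.

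*Step 2: short paths.* We show that every $k\ne0$ is reached from $\mathcal Z$ in at most $C|k|$ admissible steps.

Far from the origin, a step by $l\in\mathcal Z$ can fail to be admissible only if the current point is parallel to $l$. In that case the three steps $l',l,-l'$ are admissible, for any $l'\in\mathcal Z$ not parallel to $l$. Since $\mathcal Z$ generates $\mathbb Z^d$, every nearest-neighbour move outside a large cube takes boundedly many admissible steps. So any two points $k',k''$ outside the cube are joined in at most $C(|k'|+|k''|)$ steps.

To leave the cube, choose nonparallel $l,l'\in\mathcal Z$ with $l\cdot l'\ge0$, and with $|l'|>|l|$ if $d=2$. Such a pair exists, since otherwise all lengths in $\mathcal Z$ would agree. All steps along $l',l'+l,l'+2l,\dots$ are admissible.

To arrive at $k$, choose $l\in\mathcal Z$ not parallel to $k$ with $k\cdot l\ge0$. The steps $k+jl\to k+(j-1)l$ are admissible for $j\ge1$, and $k+jl$ lies outside the cube once $j\ge C$.

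*Step 3: coefficients.* By Steps 1 and 2, the complex span of the words of length at most $C|k|$ contains all waves of frequency $k$. For $d=2$ these form a line. For $d=3$, arrive at $k$ from both $k-l$ and $k-l'$, where $k,l,l'$ are independent; this gives the amplitudes $k\times l$ and $k\times l'$.

Form complex words from the waves $be^{il\cdot z}$, with $l\in\mathcal Z$ and $b$ in a fixed integer basis of $l^\perp$. They have the same span as the real words, and each has a single frequency. By (5.1), the amplitude of such a word of length at most $CN$ is a power of $i$ times an integer vector, divided by a positive integer. Both the vector and the integer are at most $N^{CN}$ in size.

For $0<|k|_\infty\le N$, select $d-1$ independent words of frequency $k$. The Gram determinant of their integer vectors is at least one. By Cramer's rule, each unit wave of frequency $k$ is a combination of them with coefficients at most $N^{CN}$. Expanding complex words into real ones costs a factor $C^N$. Thus every unit vector of $H_N$ is a combination of words of length at most $CN$, with coefficients of total modulus at most $N^{CN}$. Apply this to $\pi_N\psi/\|\pi_N\psi\|$. ∎

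**Lemma 5.4.** Conditions (3.1a) and (3.1b) hold.

*Proof.* Let $\delta=e^{-N^{1/8}}$ and $h=N^{-12}$. Fix $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$ and $\int\theta=1$. We first work on $H_{N^2}$, where $\|A\|\le CN^4$ and $\tilde X_j=\pi_{N^2}X_j$ has norm at most $CN^2$. For large $N$, this truncation does not affect words of length at most $CN$.

Let $P_j(b,s)$ be the time-one propagator of $\dot y=(sA+b\theta(t)\tilde X_j)y$. It is entire in $(b,s)$, and $P_j(b,0)=e^{b\tilde X_j}$. For real $b$ and $s>0$, it is the truncated propagator of the stirring $bs^{-1}\theta(t/s)q_j$, which we call a *pulse*.

*Step 1: one direction.* Let $\|\psi\|\le2$ and $\|\pi_N\psi\|\ge c$, and take the word $w=X_{j_n}\cdots X_{j_1}q_{j_0}$ from Lemma 5.3. For $\epsilon\in\{\pm1\}^n$ put
$$F_\epsilon(b,s)=\langle\psi,P_{j_n}(\epsilon_nb,s)\cdots P_{j_1}(\epsilon_1b,s)q_{j_0}\rangle,$$
with the inner product extended bilinearly. Then $|F_\epsilon|\le C$ for $|b|,|s|\le3h$. The function
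$$F(b)=(2b)^{-n}\sum_\epsilon\epsilon_1\cdots\epsilon_nF_\epsilon(b,0)=\Big\langle\psi,\frac{\sinh b\tilde X_{j_n}}b\cdots\frac{\sinh b\tilde X_{j_1}}b\,q_{j_0}\Big\rangle$$
is entire, is bounded by $N^{CN}$ for $|b|\le3\delta$, and has $F(0)=\langle\psi,w\rangle$.

Lemma B.3 gives $b\in[\delta,2\delta]$ with $|F(b)|\ge N^{-CN}$. So $|F_\epsilon(b,0)|\ge\delta^nN^{-CN}$ for some $\epsilon$. A second application of Lemma B.3 gives $s\in[h,2h]$ with
$$|F_\epsilon(b,s)|\ge e^{-CN^{9/8}}\ge e^{-N^{7/6}}.$$
We call the corresponding $n$ consecutive pulses a *block*.

*Step 2: the stirring.* We place $N^5$ blocks backwards in time, starting from $t_0=2\ell/3$. Their total duration is at most $CN^{-6}$, and $|\bar u_N|_m\le C_m\delta h^{-m-1}$, which gives (3.1a).

Suppose that the stirring has been defined on $[t_{i-1},\ell]$. Its truncated propagator is $\tilde J_{t_{i-1},\ell}=e^{\ell A/3}(I+O(N^{-2}))$. So Step 1 applies to $\psi=\tilde J_{t_{i-1},\ell}^*\phi_i$, with $\phi_i$ as in Proposition 3.4. Place the resulting block on $[t_i,t_{i-1}]$, and set $f_i=q_{j_0}$ and $g_i=\pi_N\tilde J_{t_i,\ell}f_i$. The first bound in (3.2) holds.

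*Step 3: removing the truncation.* Let $y(t)=\tilde J_{t_i,t}f_i$, and let $\mathsf W$ be the Fourier multiplier $e^{|k|}$. By (5.1), $X_j$ shifts frequencies by a bounded amount, so $\|\mathsf WX_jv\|\le CN^2\|\mathsf Wv\|$ for $v\in H_{N^2}$. As $A\le0$ commutes with $\mathsf W$, Gronwall's lemma gives $\|\mathsf Wy(t)\|\le C$. Therefore $\|(I-\pi_{N^2})X_jy(t)\|\le CN^2e^{-N^2}$. The second bound in (3.2) follows from (2.3), and Proposition 3.4 applies. ∎

## Appendix A. Proof of Proposition 3.5

*Compositions.* By Lemma B.1, each map $S_t(\cdot,\eta)$ is continuous and has open domain. Consider a finite composition of such maps and of realisable maps, defined on a compact set. Replace the realisable maps by controls one at a time, from the last to the first. At each replacement, the maps that follow are continuous near the relevant compact set. The total error and the added time can thus be made arbitrarily small.

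In particular, realisable maps are closed under composition. They are also closed under limits that are uniform on compact sets. Hence $\mathcal C$ is a closed convex cone.

*Three basic maps.* Let $\theta$ be as in Lemma 5.4, and put $\Theta(t)=\int_0^t\theta$ and $\vartheta=\theta/\|\theta\|_{L^2}$. Let $E'$ be any finite-dimensional space of smooth fields. We claim that the following maps are realisable with $E'$-valued controls:

1. $x\mapsto x+v$, if $v\in E'$;
2. $x\mapsto x+B(\xi,\xi)$, if $\xi\in E'$;
3. $x\mapsto e^{sX_U}x$, if $U,\Delta U,B(U,U)\in E'$.

For $x$ in a compact set $K$, let $x'=\pi_mx$. On $[0,\varepsilon]$ use the approximate solution $w=\bar w+y$ and the force $\eta$ given by the table.

| | $\bar w(t)$ | $y(t)$ | $\eta$ |
|---|---|---|---|
| 1 | $0$ | $x'+\Theta(t/\varepsilon)v$ | $\dot y$ |
| 2 | $\varepsilon^{-1/2}\vartheta(t/\varepsilon)\xi$ | $x'+\big(\int_0^{t/\varepsilon}\vartheta^2\big)B(\xi,\xi)$ | $\dot{\bar w}$ |
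| 3 | $s\varepsilon^{-1}\theta(t/\varepsilon)U$ | $e^{s\Theta(t/\varepsilon)X_U}x'$ | $\dot{\bar w}-A\bar w-B(\bar w,\bar w)$ |

In cases 1 and 3 the residual $r=\dot w-Aw-B(w,w)-\eta$ equals $-Ay-B(y,y)$. In case 2 it has the additional terms $-A\bar w-2B(\bar w,y)$. So $\int_0^\varepsilon\|r\|\le C_m\sqrt\varepsilon$, uniformly on $K$.

The constant $\Gamma$ in Lemma B.1 can be chosen independent of $m$ and of $\varepsilon\le1$. In each case $w(0)=x'$, and $w(\varepsilon)$ is the image of $x'$ under the map in question. Taking first $m$ large and then $\varepsilon$ small proves the claim. Case 1 with $E'=E$ is (a).

*Enlarging the control space.* We next show that, if $E'\subset\mathcal V$, every map realisable with $E'$-valued controls is realisable. Let $\eta$ be an $E'$-valued control of duration $t$, and suppose that $u_x=S_\cdot(x,\eta)$ exists on $[0,t]$ for all $x\in K$. These solutions are uniformly bounded in $C([0,t];H)\cap L^2(0,t;H^3)$, by compactness and the energy inequality.

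Put $t_i=it/n$ and $v_i=\int_{t_{i-1}}^{t_i}\eta$. Let $\zeta(s)=\int_{t_{i-1}}^s\eta$ on $[t_{i-1},t_i)$, with $\zeta(t)=0$. The path $w=u_x-\zeta$ jumps by $v_i$ at $t_i$ and ends at $u_x(t)$. Between the jumps it solves the unforced equation with residual
$$r=A\zeta+2B(u_x,\zeta)-B(\zeta,\zeta),\qquad\int_0^t\|r\|=O(1/n).$$
By Lemma B.1, alternating the unforced flow with the translations by $v_i$ approximates $S_t(\cdot,\eta)$ uniformly on $K$. These translations are realisable, so the first paragraph applies.

*Conclusion.* Cases 2 and 3 now hold with $E$-valued controls whenever the fields involved belong to $\mathcal V$. Case 2, applied to multiples of $\xi$, gives (b). For (d), compose $e^{-sX_U}$, the translation by $v\in\mathcal V$, and $e^{sX_U}$. The result is the translation by $e^{sX_U}v$. For (c), note that by (b) the cone $\mathcal C$ contains
$$B(\lambda q\pm\lambda^{-1}\xi,\ \lambda q\pm\lambda^{-1}\xi)-\lambda^2B(q,q),$$
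which tends to $\pm2B(q,\xi)$ as $\lambda\to\infty$. ∎

## Appendix B. Additional lemmas

**Lemma B.1** (Stability). For each $\Gamma$ there is $C_\Gamma$ with the following property. Let $w=\bar w+y$ solve (2.1) on $[0,T]$ with force $\eta+r$, where $\bar w$ is smooth in space and
$$\int_0^T\big(1+\|\bar w\|_{C^3}+\|y\|^2\big)\,dt\le\Gamma.$$
If $\epsilon=\|x-w(0)\|+\int_0^T\|r\|\le1/C_\Gamma$, then $\|S_t(x,\eta)-w(t)\|\le C_\Gamma\epsilon$ on $[0,T]$. The same holds if both paths undergo the same finitely many jumps.

*Proof.* The difference $v=S_\cdot(x,\eta)-w$ has no jumps. By (2.2),
$$\tfrac12\tfrac d{dt}\|v\|^2+\nu\|v\|_3^2\le C\|\bar w\|_{C^3}\|v\|^2+C(\|y\|+\|v\|)\|v\|\,\|v\|_3+\|r\|\,\|v\|.$$
As long as $\|v\|\le1$, Young's inequality and Gronwall's lemma give $\|v\|\le e^{C\Gamma}\epsilon$. With $C_\Gamma=2e^{C\Gamma}$ this bound is at most $\frac12$. It therefore persists, and the solution exists, up to time $T$. ∎

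**Lemma B.2.** If $Q$ is a trigonometric polynomial on $\mathbb T^d$ of degree at most $N\ge1$ in each variable, and $0<\delta\le1$, then
$$\max_{\mathbb T^d}|Q|\le(4\pi N/\delta)^{2dN}\max_{[0,\delta]^d}|Q|.$$

*Proof.* In one variable, $e^{iN\sigma}Q(\sigma)$ is a polynomial of degree at most $2N$ in $e^{i\sigma}$. Interpolate it at the nodes $e^{ij\delta/(2N)}$, $0\le j\le2N$, which are at least $\delta/(\pi N)$ apart. Each Lagrange polynomial is bounded by $(2\pi N/\delta)^{2N}$ on the unit circle, and there are $2N+1\le2^{2N}$ of them. Apply this in each variable. ∎

**Lemma B.3** (Two constants). There is an absolute constant $\alpha\in(0,1)$ such that every entire function $F$ with $|F|\le K$ on $\{|\zeta|\le3r\}$ satisfies
$$|F(0)|\le K^{1-\alpha}\max_{[r,2r]}|F|^\alpha.$$

*Proof.* Apply the maximum principle to $\log|F|$ on the disc slit along $[r,2r]$. The exponent $\alpha$ is the harmonic measure of the slit seen from $0$. It is positive and, by scaling, independent of $r$. ∎
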